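\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\potimes}[1]{^{\otimes #1}}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
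\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Der}{D}

\begin{document}

\title[Prime ideals of perfect complexes on stacks]
{Prime ideals of perfect complexes\\ on stacks with affine stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the prime ideals of the category of perfect complexes on any quasi-compact and quasi-separated algebraic stack with affine stabilizers, in any characteristic. Each prime comes from a subgroup scheme of a stabilizer which embeds in a vector group, together with a linear form on its additive characters. If the stack has the resolution property, these data are unique up to conjugation, scaling and field extension. We prove a tensor nilpotence theorem, classify thick $\otimes$-ideals, and show that finite subgroup schemes decide whether one complex lies in the ideal generated by another. The results apply to the representations of every affine algebraic group. For $\GL_n$ in characteristic~$p$, the primes are parametrized by infinite sequences of commuting matrices with vanishing $p$-th powers.
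\end{abstract}

\maketitle

\section*{Introduction}

Balmer~\cite{bal05} attached to every tensor triangulated category $\cat K$ a space of prime ideals $\Spc(\cat K)$ and proved that it classifies the radical thick $\otimes$-ideals of~$\cat K$. This classification becomes concrete once the primes are known. He found them for perfect complexes on a topologically noetherian scheme, using Thomason~\cite{thom}, and for the stable category of a finite group scheme, using Benson, Carlson and Rickard~\cite{bcr} and Friedlander and Pevtsova~\cite{fp}. Both examples concern the category $\Perf(X)$ of perfect complexes on an algebraic stack~$X$, the second one through $X=BG$.

Each example has since been enlarged. On the geometric side, the spectrum is the underlying space $|X|$ for quasi-compact and quasi-separated schemes by Buan, Krause and Solberg~\cite{bks}, for tame stacks by Hall~\cite{hall}, and for stacks of finite cohomological dimension which satisfy the Thomason condition by Hall and Rydh~\cite{hr}. In positive characteristic, these hypotheses force the stabilizers to be linearly reductive. On the modular side, the spectrum is that of the cohomology ring for finite groups acting on affine schemes by Lau~\cite{lau23}, and for finite flat group schemes over noetherian rings by Barthel, Benson, Iyengar, Krause and Pevtsova~\cite{bbikp}. The most general result of this kind, due to Lau~\cite{lau26}, covers all stacks with a finite locally free cover by an affine scheme. There the stabilizers are finite.

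This leaves out stacks as simple as $B\Ga$ and $B\GL_2$ in characteristic~$p$. Their unbounded derived categories are not compactly generated~\cite{hnr}. The cohomology ring of the first is not noetherian, and that of the second is the ground field. For smooth connected groups, Friedlander~\cite{fri} has built a support theory out of Frobenius kernels and classified the ideals which he calls $(r)$-complete. To our knowledge, the primes were not known for affine algebraic groups in general, let alone for stacks with such stabilizers.

\smallbreak

We treat all stacks with affine stabilizers by means of a single definition. An \emph{elementary point} of $X$ is a quadruple $\varphi=(K,x,E,\xi)$. Here $x$ is a point of $X$ over an algebraically closed field~$K$, the subgroup scheme $E\subset\Aut(x)$ embeds in some $\Ga^d$, and $\xi:\Hom(E,\Ga)\to K$ is a linear form whose kernel contains no non-zero Frobenius-stable subspace. In characteristic zero we require $E=1$. Let $\Pi(X)$ be the set of elementary points up to isomorphism, rescaling of~$\xi$ and extension of~$K$. This equivalence relation makes no reference to perfect complexes.

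In characteristic $p$, the form $\xi$ makes $K[u]/(u^p)$ act on representations of~$E$. Let $\cat P_\varphi\subset\Perf(X)$ consist of the complexes whose fibre at $x$ is perfect over $K[u]/(u^p)$. In characteristic zero, let it consist of those whose fibre vanishes. Put $\sigma(a)=\{\varphi\mid a\notin\cat P_\varphi\}$ and take these \emph{rank varieties} as a basis of closed subsets of~$\Pi(X)$. Theorems~\ref{surj-thm} and~\ref{inj-thm} say:

\begin{Thm*}[\textbf{Description of the spectrum}]
Let $X$ be a quasi-compact and quasi-separated algebraic stack with affine stabilizers.
\begin{enumerate}
\item[(a)] The primes of $\Perf(X)$ are exactly the subcategories $\cat P_\varphi$.
\item[(b)] If $X$ has the resolution property, then $\varphi\mapsto\cat P_\varphi$ is a homeomorphism
$$\Pi(X)\simeq\Spc\big(\Perf(X)\big).$$
\end{enumerate}
\end{Thm*}

Part~(b) applies to every quotient of a quasi-affine scheme by~$\GL_n$, and to $BG$ for every affine group scheme $G$ of finite type over a field. Groups $E$ of positive dimension cannot be avoided in this description. Nevertheless, finite groups suffice to compare two given objects, as Theorem~\ref{class-thm} shows:

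\begin{Thm*}[\textbf{Classification of thick $\boldsymbol\otimes$-ideals}]
Let $X$ be a quasi-compact and quasi-separated algebraic stack with affine stabilizers. Via~$\sigma$, the thick $\otimes$-ideals of $\Perf(X)$ correspond bijectively to the unions of closed subsets of $\Pi(X)$ with quasi-compact complement. A complex $a$ lies in the ideal generated by $b$ if and only if the support variety of $a$ is contained in that of $b$ on every finite elementary subgroup of every geometric stabilizer.
\end{Thm*}

Section~\ref{elem-sect} prepares the case of subgroups of~$\Ga^d$. Section~\ref{nil-sect} proves that $\otimes$-nilpotence of morphisms is detected on such subgroups, and Section~\ref{class-sect} deduces Part~(a) and the classification. The outline is inherited from the finite case: see Serre~\cite{serre}, Quillen~\cite{qui}, Suslin, Friedlander and Bendel~\cite{sfb}, Bendel~\cite{ben} and Suslin~\cite{sus} for groups, and~\cite{thom,hall,lau23,lau26} for the reduction to residual gerbes. The additional ingredient is a weight estimate, Lemma~\ref{kernel-lem}, which allows us to pass to subgroups of infinite index.

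Part~(b) occupies Section~\ref{sep-sect}. Cohomology classes do not separate the points, so we lift two points with the same prime along projective morphisms until their stabilizer becomes elementary. The main step measures the size of an object at a prime, using idempotents of symmetric groups. Section~\ref{ex-sect} gives examples, among them Theorem~\ref{gl-thm}:

\begin{Thm*}
Let $k$ be a field of characteristic $p>0$. The primes of the bounded derived category of finite-dimensional representations of $\GL_{n,k}$ correspond bijectively to the sequences $(B_0,B_1,\ldots)$ of commuting $n\times n$ matrices with $B_i^p=0$ over algebraically closed extensions of~$k$, taken up to field extension, simultaneous conjugation and the rescalings $B_i\mapsto c^{1/p^i}B_i$ with $c\neq0$.
\end{Thm*}

\tableofcontents

\section{Terminology and notation}
\label{basis-sect}

\begin{Not}
\label{tt-not}
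Our tensor triangulated categories $\cat K$ are essentially small and rigid, with unit~$\unit$ and duals~$a^\vee$. We write $\ideal a$ for the thick $\otimes$-ideal generated by~$a$, and $\supp(a)=\{\cat P\in\Spc(\cat K)\mid a\notin\cat P\}$. By~\cite{bal05}, the space $\Spc(\cat K)$ is spectral, its quasi-compact opens are the complements of the supports, all thick $\otimes$-ideals are radical, and $a\in\ideal b$ if and only if $\supp(a)\subset\supp(b)$. In particular $\ideal a\cap\ideal b=\ideal{a\otimes b}$.

We use the following from~\cite[\S\S\,2 and~5]{bal10}. For a morphism $f$, the objects $a$ such that $f\potimes n\otimes\id_a=0$ for some $n$ form a thick $\otimes$-ideal. For homogeneous $\zeta\in\Hom^*(\unit,\unit)$ we have $\zeta^2\otimes\id_{\cone(\zeta)}=0$. There is a natural map $\rho$ from $\Spc(\cat K)$ to the homogeneous spectrum of $\Hom^*(\unit,\unit)$, such that $\zeta\in\rho(\cat P)$ if and only if $\cone(\zeta)\notin\cat P$.
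\end{Not}

\begin{Not}
\emph{Stack} means quasi-compact and quasi-separated algebraic stack, and $\Spc(X)$ stands for $\Spc(\Perf(X))$. Functors on complexes are derived. A stack has the \emph{resolution property} if every quasi-coherent sheaf is a quotient of a sum of vector bundles. A \emph{group} is an affine group scheme of finite type over a field, not necessarily reduced, and subgroups are closed subgroup schemes. We write $\Der(G)=\Perf(BG)$ for the bounded derived category of finite-dimensional representations, and $H^*(G)$ for cohomology with trivial coefficients. Our reference for groups is~\cite{jan}.
\end{Not}

\begin{Rem}
We rely on the following known facts about a stack~$X$.
\begin{enumerate}
\item[(S1)] Cohomology commutes with filtered colimits of quasi-coherent sheaves. If $X=\lim X_\lambda$ is a cofiltered limit with affine transition maps, then $\Perf(X)$ is the colimit of the $\Perf(X_\lambda)$. This follows from the affine case by smooth descent, which involves only a finite limit once the Tor-amplitude is bounded.
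\item[(S2)] Every $X$ is such a limit with all $X_\lambda$ of finite presentation over~$\mathbb Z$, see~\cite{ryd23}. This is needed only when $X$ is not noetherian.
\item[(S3)] The space $|X|$ is sober. The reduced closure $Z$ of a point $x\in|X|$ has a dense quasi-compact open which is a gerbe over an integral affine scheme. Its generic fibre is the \emph{residual gerbe}~$\calG_x$, a gerbe over a field, and $\calG_x\to Z$ is a flat monomorphism. See~\cite[App.\,B]{ryd11}.
\item[(S4)] A gerbe over a field $k$ with affine stabilizers has the resolution property. Its coherent sheaves are vector bundles and its perfect complexes are bounded complexes of those, see~\cite[\S\,3]{lau26}. For a field extension $L/k$, we have $\Hom(a_L,b_L)=\Hom(a,b)\otimes_kL$.
\item[(S5)] Let $\pi:Y\to X$ be \emph{flat projective}, meaning flat, finitely presented and closed in a projective bundle. Then $\pi_*$ preserves perfect complexes, commutes with base change and satisfies the projection formula. If $X$ has the resolution property, so does~$Y$.
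\end{enumerate}
\end{Rem}

\section{Elementary groups and elementary points}
\label{elem-sect}

Until Definition~\ref{point-def}, the field $K$ is algebraically closed of characteristic $p>0$.

\begin{Not}
For a group $G$ over $K$, let $M(G)=\Hom(G,\Ga)=H^1(G)$, with the Frobenius operator $Fm=m^p$. Let $A_r\subset K[t]=\calO(\Ga)$ be the $\Ga$-module of polynomials of degree less than~$p^r$. Multiplication of polynomials gives, for $m\in M(G)$,
\begin{equation}
\label{A-eq}
m^*A_r\simeq\bigotimes_{0\le i<r}(F^im)^*A_1.
\end{equation}

The ring $H^*(G)$ carries natural Steenrod operations, which are additive, are $p$-semilinear and satisfy the Cartan formulas; see~\cite{may}, \cite[\S\,1]{sfb} and~\cite{bikp21}. Let $m\in M(G)$. For $p=2$ we have $\Sq^0m=Fm$ and $\Sq^1m=m^2=:\beta m$, and higher squares vanish on~$m$. For $p$ odd, put $\beta m:=\beta P^0m$. Then
$$P^0m=Fm,\qquad P^0\beta m=\beta Fm,\qquad P^1\beta m=(\beta m)^p,$$
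and the remaining operations $P^i$ and $\beta P^i$ vanish on $m$ and on~$\beta m$. Up to a fixed non-zero scalar, $\beta m$ is the class of the cocycle $\sum_{0<i<p}\frac1p\binom pi m^i\otimes m^{p-i}$.
\end{Not}

\begin{Lem}
\label{proper-lem}
If $H$ is a proper subgroup of a unipotent group $G$, then some non-zero $m\in M(G)$ vanishes on~$H$.
\end{Lem}

\begin{proof}
The scheme $G/H$ is quasi-affine, so $\calO(G/H)/K$ is non-zero and has a non-zero $G$-invariant. Its representative $m$ with $m(1)=0$ is additive and vanishes on~$H$.
\end{proof}

\begin{Def}
A group $E$ over $K$ is \emph{elementary} if it embeds in some~$\Ga^d$. We do not require it to be finite.
\end{Def}

For such an $E$, the Hopf algebra $\calO(E)$ is primitively generated, so it is the restricted enveloping algebra of $M=M(E)$, see~\cite[\S\,6]{mm}. Choose a basis $(m_j)$ of~$M$; it is at most countable. The monomials in the $m_j$ with exponents less than $p$ form a basis of~$\calO(E)$. Hence a finite-dimensional representation of $E$ is a vector space with commuting operators $\partial_j$, almost all zero, such that $\partial_j^p=0$. It also follows that
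$$H^*(E)=\Sym(M)\quad(p=2),\qquad H^*(E)=\Lambda(M)\otimes\Sym(\beta M)\quad(p\text{ odd}).$$

Let $\xi:M\to K$ be linear. Define a ring map $H^*(E)\to K[T]$ by $m\mapsto\xi(m)T$ if $p=2$, and by $m\mapsto0$ and $\beta m\mapsto\xi(m)^pT$ if $p$ is odd. Call its kernel~$\gp_\xi$. In both cases, $\beta m\in\gp_\xi$ if and only if $\xi(m)=0$. Following Carlson~\cite{car}, we let $u$ act as $\sum_j\xi(m_j)\partial_j$ and put
$$\cat P(E,\xi)=\{\,a\in\Der(E)\mid a\text{ is perfect over }K[u]/(u^p)\,\}.$$

\begin{Prop}
\label{elem-prop}
The subcategory $\cat P(E,\xi)$ is the unique prime of $\Der(E)$ whose image under $\rho$ is~$\gp_\xi$. For $m\in M$, it contains $m^*A_1$ if and only if $\xi(m)\neq0$.
\end{Prop}

\begin{proof}
We change the Hopf structure, as in~\cite{as}. The same coalgebra with the relations $m_j^p=0$ defines the group scheme $E_0=\prod_j\alpha_p$, and hence a second rigid tensor product on~$\Der(E)$. The common unit generates, so every thick subcategory is an ideal for both products. By the formula $\ideal a\cap\ideal b=\ideal{a\otimes b}$, both have the same primes. They also have the same map~$\rho$ and the same classes~$\beta m_j$.

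Every object is inflated from a finite quotient $\alpha_p^n$ of~$E_0$. For that quotient, $\rho$ is a homeomorphism, see~\cite{bcr,bikp18} and~\cite[Prop.\,8.5]{bal10}. By naturality, every support in $\Spc(\Der(E))$ is a preimage under~$\rho$, so $\rho$ is injective.

The scalars $\xi(m_j)$ define a homomorphism $\alpha_p\to E_0$. The complexes which are perfect over $K[u]/(u^p)$ form the prime of $\Der(\alpha_p)$ above the nilradical. Its preimage $\cat P(E,\xi)$ is therefore a prime above~$\gp_\xi$. In particular, it does not depend on the basis.

The last assertion is clear for $m=0$. Otherwise choose a basis containing~$m$. Then $u$ acts on $m^*A_1$ as $\xi(m)\,d/dt$.
\end{proof}

\begin{Rem}
\label{nat-rem}
By uniqueness, $\cat P(E,\xi)$ is unchanged by rescaling $\xi$ and is the preimage of $\cat P(E_L,\xi_L)$ for any algebraically closed $L\supset K$. Likewise, for a homomorphism $h:E'\to E$ of elementary groups, the preimage of $\cat P(E',\xi')$ is $\cat P(E,\xi'\circ h^*)$.
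\end{Rem}

\begin{Def}
For $i\ge0$, let $\xi_i$ be the linear form $m\mapsto\xi(F^im)^{1/p^i}$. We call $\xi$ \emph{faithful} if $\bigcap_i\ker\xi_i=0$. This condition is preserved by field extension.
\end{Def}

The next lemma is a version of Serre's argument~\cite{serre}.

\begin{Lem}
\label{serre-lem}
Let $G\to E$ be a homomorphism to an elementary group. If the kernel $I$ of $H^*(E)\to H^*(G)$ lies in $\gp_\xi$ for a faithful~$\xi$, then $I\cap H^2(E)=0$.
\end{Lem}

\begin{proof}
The ideal $I$ is stable under Steenrod operations. Let $p$ be odd and let $c=\sum_lx_ly_l+\beta z\in I$, with $x_l,y_l,z\in M$. For $s\ge1$ put
$$c_s=\sum_l\big((\beta x_l)^{p^{s-1}}F^sy_l-(\beta y_l)^{p^{s-1}}F^sx_l\big).$$
Then $c_1=\beta P^0c$ and $c_{s+1}=P^{p^{s-1}}c_s$. So $I$ contains
$$\beta P^{p^{s-1}}c_s=\sum_l\big((\beta x_l)^{p^s}\beta F^sy_l-(\beta y_l)^{p^s}\beta F^sx_l\big).$$
View $\omega=\sum_lx_l\wedge y_l$ as an alternating form on~$M^*$. That the above class lies in $\gp_\xi$ means $\omega(\xi_0,\xi_s)=0$. Starting from $(P^0)^ic$ instead of $c$ gives $\omega(\xi_i,\xi_{i+s})=0$. By faithfulness, the $\xi_i$ span the dual of every finite-dimensional subspace of~$M$, so $\omega=0$. Now $\beta F^iz=(P^0)^ic\in\gp_\xi$ for all~$i$, hence $z=0$.

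For $p=2$, view $c=\sum_lx_ly_l$ as a quadratic form on $M^*$, with polar form~$\omega$. The classes $c_s=\sum_l(x_l^{2^s}F^sy_l+y_l^{2^s}F^sx_l)$ satisfy $c_1=\Sq^1c$ and $c_{s+1}=\Sq^{2^s}c_s$. Applying this to all $(\Sq^0)^ic$ gives $c(\xi_i)=0$ and $\omega(\xi_i,\xi_{i+s})=0$. Thus $c$ vanishes on the span of the $\xi_i$, and $c=0$.
\end{proof}

\begin{Def}
\label{point-def}
In characteristic zero, only the trivial group is called elementary. Its linear form $0$ is faithful and $\cat P(1,0)=0$.

Let $X$ be a stack with affine stabilizers. An \emph{elementary point} $\varphi=(K,x,E,\xi)$ of $X$ consists of an algebraically closed field $K$, an object $x\in X(K)$, an elementary subgroup $E\subset\Aut(x)$ and a faithful form $\xi$ on~$M(E)$. It defines a morphism $BE\to X$, also written~$\varphi$, and a prime
$$\cat P_\varphi=\{\,a\in\Perf(X)\mid\varphi^*a\in\cat P(E,\xi)\,\}.$$
Two elementary points are \emph{equivalent} if, over some common extension of their fields, there is an isomorphism $x\simeq x'$ carrying $E$ to $E'$ and $\xi$ to $c\,\xi'$ with $c\neq0$. By Remark~\ref{nat-rem}, equivalent points have the same prime. Let $\Pi(X)$ be the set of equivalence classes. We topologize it by taking the sets $\sigma(a)=\{\varphi\mid a\notin\cat P_\varphi\}$ as a basis of closed subsets.

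A representable morphism $Y\to X$ is injective on stabilizers, so it maps elementary points to elementary points. A \emph{lift} of $\varphi$ is an elementary point of $Y$ whose image is obtained from $\varphi$ by field extension.
\end{Def}

\section{Multiplicative families and nilpotence}
\label{nil-sect}

\begin{Def}
A \emph{multiplicative family} in $\cat K$ is a class $\cat S$ of \emph{non-zero} morphisms which contains $\id_\unit$ and is closed under $\otimes$ and isomorphism. By Zorn's Lemma it lies in a maximal one. A family in $\Perf(X)$ \emph{survives} on a stack $Y\to X$ if none of its members pulls back to zero. We say ``on $G$'' for ``on~$BG$''.
\end{Def}

Maximal families serve here as a substitute for the homological primes of~\cite{bal20}. In all vanishing questions, we may replace $f:a\to b$ by its adjoint $\unit\to a^\vee\otimes b$.

\begin{Lem}
\label{max-lem}
Let $\cat S$ be maximal. Then
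$$\cat P(\cat S)=\{\,a\mid f\otimes\id_a=0\text{ for some }f\in\cat S\,\}$$
is a prime. A homogeneous class $\zeta$ lies in $\gp(\cat S):=\rho(\cat P(\cat S))$ if and only if $\zeta\notin\cat S$, if and only if $\zeta^n\otimes f=0$ for some $n\geq1$ and $f\in\cat S$.
\end{Lem}

\begin{proof}
By maximality, $g\notin\cat S$ if and only if $g\potimes n\otimes f=0$ for some $n\geq1$ and $f\in\cat S$. By~\ref{tt-not}, $\cat P(\cat S)$ is a directed union of proper thick $\otimes$-ideals. As it is radical, $a\notin\cat P(\cat S)$ is equivalent to $\id_a\in\cat S$. So it is prime.

If $\zeta\in\cat S$, then $\cone(\zeta)\in\cat P(\cat S)$ by~\ref{tt-not}. Conversely, suppose $\cone(\zeta)\in\cat P(\cat S)$ and $\zeta^n\otimes f=0$ with $f\in\cat S$. Some $g\in\cat S$ vanishes on $\cone(\zeta^n)$, so $g$ is a multiple of~$\zeta^n$. Then $g\otimes f=0$, which is impossible.
\end{proof}

\begin{Thm}
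\label{nil-thm}
Let $X$ be a stack with affine stabilizers and let $\cat S$ be a multiplicative family in $\Perf(X)$. There are an elementary point $\varphi=(K,x,E,\xi)$ and a maximal family $\cat T\supset\varphi^*\cat S$ in $\Der(E)$ such that $\cat P(\cat T)=\cat P(E,\xi)$.
\end{Thm}

We need four lemmas. The first two reduce the problem to groups.

\begin{Lem}
\label{two-lem}
Let $X$ be any stack, $Z$ a closed substack and $U$ a quasi-compact open with $|X|=|Z|\cup|U|$. Every multiplicative family in $\Perf(X)$ survives on $Z$ or on~$U$.
\end{Lem}

\begin{proof}
Let $f:\unit\to a$ vanish on $U$ and let $g:\unit\to b$ vanish on~$Z$. We show that $f\otimes g\potimes n=0$ for some~$n$.

Write $X=\lim X_\lambda$ as in~(S2). Then $Z$ is the limit of its schematic images $Z_\lambda\subset X_\lambda$. By~(S1), $U$, $f$ and $g$ descend to some $X_\lambda$ in such a way that $f$ vanishes on $U_\lambda$ and $g$ on~$Z_\lambda$. The complement of $|Z_\lambda|\cup|U_\lambda|$ is constructible and has empty preimage in~$X$, hence in some~$X_\mu$. So we may assume that $X$ is noetherian, and then that $j:U\to X$ is the complement of~$Z$.

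Let $\iota:I\to\calO_X$ be the ideal of~$Z$. Let $N$ be a bounded complex with quasi-coherent cohomology supported on~$Z$. We claim that every morphism $h:c\to N$ with $c$ pseudo-coherent satisfies $h\circ(\iota\potimes n\otimes\id_c)=0$ for large~$n$. Since $I\potimes n\otimes c$ is again pseudo-coherent, the complexes $N$ with this property are closed under extensions. So we may take $N$ to be a shifted sheaf. By~(S1) we may take it coherent, and then killed by~$I$. Now $N\to\calO_Z\otimes N$ is a split monomorphism, so $\iota\otimes\id_N=0$ and $n=1$ works.

The morphism $f$ factors through the fibre of $a\to j_*j^*a$, to which the claim applies. Hence $f\circ\iota\potimes n=0$ for some~$n$. By adjunction, $\unit\to b\to\calO_Z\otimes b$ is zero, so $g$ factors through $\iota\otimes\id_b$. Therefore $f\otimes g\potimes n=0$.
\end{proof}

\begin{Lem}
\label{point-lem}
Every multiplicative family in $\Perf(X)$ survives on $\Aut(x)$ for some geometric point $x$ of~$X$.
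\end{Lem}

\begin{proof}
By~(S1) and Zorn's Lemma, there is a minimal closed substack $Z$ on which the family survives. It is not empty. By Lemma~\ref{two-lem} and minimality, $Z$ is reduced and the family survives on every non-empty quasi-compact open $U\subset Z$. It then survives on the closure of~$U$, so $U$ is dense and $Z$ is irreducible. By~(S3) and~(S1), the family survives on the residual gerbe at the generic point of~$Z$. Extend scalars to an algebraic closure, using~(S4).
\end{proof}

In the next two lemmas, $G$ is a group over an algebraically closed field $K$ of characteristic $p>0$, and $\cat S$ is a maximal family in~$\Der(G)$. The first one adapts the passage to closed points of~\cite{bikp18}.

\begin{Lem}
\label{rational-lem}
Let $\zeta_0,\zeta\in H^2(G)$ with $\zeta_0\in\cat S$. There are an algebraically closed field $L\supset K$, a maximal family $\cat T\supset\cat S_L$ and $\tau\in L$ such that $\zeta-\tau\zeta_0\in\gp(\cat T)$.
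\end{Lem}

\begin{proof}
We may assume that $\zeta-\tau\zeta_0\in\cat S$ for all $\tau\in K$. Then $\cat S$ contains the value at $(\zeta,\zeta_0)$ of every non-zero binary form. Let $c=\cone(\zeta-t\zeta_0)$, over~$K(t)$. Suppose $f\otimes\id_c=0$ for some $f:a\to b$ in~$\cat S$. Then $f$ is a multiple of $\zeta-t\zeta_0$. Clearing denominators, we get
$$q(t)f=(\zeta-t\zeta_0)\,h(t),\qquad 0\neq q\in K[t],\quad h\in\Hom^*(a,b)[t].$$
Invert $\zeta_0$ and substitute $t=\zeta/\zeta_0$. This shows that a non-zero binary form in $\zeta,\zeta_0$ kills~$f$, which is impossible. So no member of $\cat S$ vanishes on $c$, nor, by~\ref{tt-not}, on a tensor power of~$c$. Take $L$ to be an algebraic closure of $K(t)$, let $\tau=t$, and let $\cat T$ contain $\cat S_L$ and~$\id_c$.
\end{proof}

\begin{Lem}
\label{kernel-lem}
Let $m\in M(G)$. If $\beta F^im\in\gp(\cat S)$ for all $i\ge0$, then $\cat S$ survives on~$\ker m$.
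\end{Lem}

\begin{proof}
We first work on~$\Ga$. Put $q=p^r$ and let $j:(A_r/K)[-1]\to\unit$ be the fibre of $\unit\to A_r$. We claim that
\begin{equation}
\label{weight-eq}
j\potimes n\otimes\id_{A_r}=0\qquad\text{for }n\ge q.
\end{equation}
Grade everything by $\deg t=1$. The morphism in question is an element of degree zero of $H^n(\Ga,N^\vee\otimes A_r)$, where $N=(A_r/K)\potimes n\otimes A_r$. The module $N^\vee$ has a graded filtration by trivial modules of degrees at least $-(n+1)(q-1)$. On the Frobenius kernel $\mathbb G_{a(r)}$, the module $A_r$ is the regular representation. Hence $H^n(\Ga,A_r)=H^n(\Ga/\mathbb G_{a(r)})$. By the normalized cobar complex, this is a subquotient of $(t^qK[t^q])\potimes n$, so it lives in degrees at least~$nq$. Thus $H^n(\Ga,N^\vee\otimes A_r)$ lives in degrees at least $nq-(n+1)(q-1)=n-q+1$. This proves~\eqref{weight-eq}.

Now suppose that $f:\unit\to a$ in $\cat S$ vanishes on $\ker m$. Let $Q\subset\Ga$ be the image of~$m$. By Shapiro's Lemma, $\unit\to a\to a\otimes\calO(Q)$ is zero. The $Q$-module $K[t]$ is injective, so $K\to K[t]$ factors through~$\calO(Q)$. By~(S1), it follows that $\unit\to a\to a\otimes m^*A_r$ is zero for some~$r$. So $f$ factors through $\id_a\otimes m^*j$, and~\eqref{weight-eq} gives $m^*A_r\in\cat P(\cat S)$.

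By~\eqref{A-eq}, some $(F^im)^*A_1$ lies in~$\cat P(\cat S)$. Up to a non-zero scalar, $\beta t$ is the class of the extension $0\to K\to A_1\xrightarrow{d/dt}A_1\to K\to0$, so $\cone(\beta t)\in\ideal{A_1}$. Therefore $\cone(\beta F^im)\in\cat P(\cat S)$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nil-thm}]
By Lemma~\ref{point-lem}, $\cat S$ survives on a geometric stabilizer~$G$. Let $\pi:Y\to BG$ be the bundle of complete flags in a faithful representation. As $\pi_*\calO_Y=\calO_{BG}$, the functor $\pi^*$ is fully faithful and $\cat S$ survives on~$Y$. By Lemma~\ref{point-lem} again, after a field extension it survives on a trigonalizable subgroup of~$G$. That subgroup has a normal unipotent subgroup with diagonalizable quotient, and restriction to it is faithful. So we may replace $G$ by a unipotent subgroup, over an algebraically closed field~$K$.

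Suppose that $K$ has characteristic zero. If $f:\unit\to a$ vanishes on the trivial subgroup, it factors through $\tau_{\le-1}a$. Then $f\potimes n$ factors through a complex in degrees at most $-n$. It is zero for $n>\dim G$, since $G$ has cohomological dimension $\dim G$. So $\cat S$ survives on the trivial group and we are done.

Let the characteristic be $p>0$. We may assume that $\cat S$ survives on no proper subgroup of $G_L$, for any algebraically closed $L\supset K$. Indeed, an infinite sequence of replacements would give a strictly decreasing sequence of subgroups of $G$ over the union of the fields.

Let $\Phi$ be the intersection of the kernels of all $m\in M=M(G)$. Finitely many suffice, so $E=G/\Phi$ is elementary, and $M(E)=M$. Enlarge $\cat S$ to a maximal family $\cat T$ in~$\Der(G)$. We claim that, after extending $K$ and enlarging~$\cat T$, the preimage of $\gp(\cat T)$ in $H^*(E)$ is $\gp_\xi$ for some~$\xi$.

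If $\beta M\subset\gp(\cat T)$, take $\xi=0$. Otherwise choose a basis $m_0,m_1,\ldots$ with $\beta m_0\in\cat T$. Apply Lemma~\ref{rational-lem} successively to $\zeta_0=\beta m_0$ and $\zeta=\beta m_j$, obtaining scalars~$\tau_j$. Pass to the union of the fields and to a maximal family containing all the families constructed, which exists by~(S4). Put $\xi(m_0)=1$ and $\xi(m_j)=\tau_j^{1/p}$. By Lemma~\ref{max-lem}, the preimage of $\gp(\cat T)$ is a homogeneous prime which contains $\beta(\ker\xi)$ but not $\beta m_0$. The only such prime is~$\gp_\xi$.

The form $\xi$ is faithful. Otherwise, some $m\ne0$ has $\xi(F^im)=0$ for all~$i$, and Lemma~\ref{kernel-lem} makes $\cat S$ survive on the proper subgroup~$\ker m$. By Lemma~\ref{serre-lem}, the last map of the exact sequence
$$0\to H^1(E)\xrightarrow{\ \sim\ }H^1(G)\to H^1(\Phi)^E\to H^2(E)\to H^2(G)$$
is injective. Hence $H^1(\Phi)^E=0$. As $E$ and $\Phi$ are unipotent, this forces $H^1(\Phi)=0$ and then $\Phi=1$. So $G=E$, and $\cat P(\cat T)=\cat P(E,\xi)$ by Proposition~\ref{elem-prop}.
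\end{proof}

\begin{Cor}
\label{nil-cor}
A morphism of perfect complexes on a stack with affine stabilizers is $\otimes$-nilpotent if and only if it is so on every elementary subgroup of every geometric stabilizer.
\end{Cor}

\begin{proof}
If it is not $\otimes$-nilpotent, apply Theorem~\ref{nil-thm} to the family of its powers.
\end{proof}

\section{Classification of thick subcategories}
\label{class-sect}

From now on, all stacks have affine stabilizers. We pass from nilpotence to primes in the manner of~\cite{bal18}.

\begin{Thm}
\label{surj-thm}
Every prime of $\Perf(X)$ is $\cat P_\varphi$ for some elementary point~$\varphi$.
\end{Thm}

\begin{proof}
Let $\cat P$ be a prime. The morphisms which become isomorphisms between non-zero objects in $\Perf(X)/\cat P$ form a multiplicative family~$\cat S$. Take $\varphi$ and $\cat T$ as in Theorem~\ref{nil-thm}. If $a\notin\cat P$, then $\id_a\in\cat S$, so $\varphi^*a\notin\cat P(\cat T)$. If $a\in\cat P$, then the fibre $f:b\to\unit$ of the coevaluation $\unit\to a\otimes a^\vee$ lies in~$\cat S$. It satisfies $f\otimes\id_a=0$, so $\varphi^*a\in\cat P(\cat T)$. Hence $\cat P=\cat P_\varphi$.
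\end{proof}

\begin{Thm}
\label{class-thm}
The assignment $\cat J\mapsto\bigcup_{a\in\cat J}\sigma(a)$ is a bijection from the thick $\otimes$-ideals of $\Perf(X)$ onto the unions of closed subsets of $\Pi(X)$ with quasi-compact complement. For $a,b\in\Perf(X)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $a\in\ideal b$.
\item[(ii)] $\sigma(a)\subset\sigma(b)$.
\item[(iii)] For every geometric point $x$ and every finite elementary subgroup $E$ of $\Aut(x)$, we have $\supp(a|_{BE})\subset\supp(b|_{BE})$.
\end{enumerate}
\end{Thm}

\begin{proof}
The map $\Pi(X)\to\Spc(X)$ is surjective and $\Pi(X)$ has the induced topology. So the two spaces have the same lattice of open subsets, and the bijection and (i)$\Leftrightarrow$(ii) follow from~\cite[Thm.\,4.10]{bal05}. Clearly (i) implies~(iii).

Suppose that (ii) fails at $\varphi=(K,x,E,\xi)$. We may assume that the characteristic is positive. Only finitely many $\partial_j$ act non-trivially on chosen complexes representing $\varphi^*a$ and~$\varphi^*b$. Let $M_0\subset M(E)$ be the span of the corresponding~$m_j$. Whether these complexes lie in $\cat P(E,\xi)$ depends only on~$\xi|_{M_0}$.

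The subgroups of $E$ generated by a Frobenius kernel and by finitely many points of the $\Fp$-vector space $E(K)$ are finite. They form a directed family, which contains every infinitesimal neighbourhood of every closed point. Hence $M_0\to M(E')$ is injective for one of them, say~$E'$. Extend $\xi|_{M_0}$ to a linear form $\xi'$ on~$M(E')$. By Remark~\ref{nat-rem}, the prime $\cat P(E',\xi')$ contains the restriction of $b$ but not that of~$a$. So (iii) fails.
\end{proof}

\section{Separation of points}
\label{sep-sect}

\begin{Thm}
\label{inj-thm}
If $X$ has the resolution property, then elementary points with the same prime are equivalent. Consequently, $\Pi(X)\to\Spc(X)$ is a homeomorphism.
\end{Thm}

We shall use three operations which preserve equality of primes. They are given by Propositions~\ref{lift-prop}, \ref{gerbe-prop} and~\ref{generic-prop}.

For $\pi:Y\to X$ flat projective and $c\in\Perf(Y)$, write $\pi_\sharp c=\pi_*(c\otimes c^\vee)$. The following is a variant of the description of the image of $\Spc(\pi^*)$ in~\cite{bal18}.

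\begin{Lem}
\label{push-lem}
We have $c\in\ideal{\pi^*\pi_\sharp c}$, and $\supp(\pi_\sharp c)$ is the image of $\supp(c)$ in~$\Spc(X)$.
\end{Lem}

\begin{proof}
By adjunction, the coevaluation $\unit\to c\otimes c^\vee$ factors through $\pi^*\pi_\sharp c$. So $c$ is a retract of $\pi^*\pi_\sharp c\otimes c$, and the image of $\supp(c)$ lies in $\supp(\pi_\sharp c)$.

Let $\cat P$ be outside this image. The constructible sets $\supp(c\otimes\pi^*b)\smallsetminus\supp(\pi^*d)$, for $b\notin\cat P$ and $d\in\cat P$, form a filtered family with empty intersection. So one of them is empty, and $c\otimes c^\vee\otimes\pi^*b\in\ideal{\pi^*d}$. The projection formula gives $\pi_\sharp c\otimes b\in\ideal d\subset\cat P$, hence $\pi_\sharp c\in\cat P$.
\end{proof}

\begin{Prop}
\label{lift-prop}
Let $\pi:Y\to X$ be flat projective and suppose $\cat P_\varphi=\cat P_\psi$ on~$X$. Let $Z\subset\Spc(Y)$ be a closed subset containing the prime of some lift of~$\varphi$. Then $\varphi$ and $\psi$ have lifts with the same prime, and this prime can be chosen in~$Z$.
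\end{Prop}

\begin{proof}
Let $\Lambda_\varphi\subset\Spc(Y)$ be the set of primes of lifts of $\varphi=(K,x,E,\xi)$, and put $Y_E=Y\times_XBE$. We claim that $\Lambda_\varphi$ is the image of the fibre of $\Spc(Y_E)\to\Spc(BE)$ over $\cat P(E,\xi)$.

Every lift gives a prime in this fibre. Conversely, by Theorem~\ref{surj-thm}, a prime in the fibre comes from an elementary point $(L,y,E',\xi')$ of~$Y_E$. Here $E'\subset E_L$, which settles the case of characteristic zero. In characteristic~$p$, let $\xi''$ be the form on $M(E_L)$ induced by~$\xi'$. By Remark~\ref{nat-rem} and the last part of Proposition~\ref{elem-prop}, the restriction of $\xi''$ to $M(E)$ has kernel $\ker\xi$. So $\xi''=\xi_L$ after rescaling. The elements of $M(E_L)$ which vanish on $E'$ form an $F$-stable subspace of $\ker\xi_L$, hence are zero. By Lemma~\ref{proper-lem}, $E'=E_L$. This proves the claim.

It follows that $\Lambda_\varphi$ is quasi-compact. By Lemma~\ref{push-lem} for $Y_E\to BE$ and base change, $\Lambda_\varphi$ meets $\supp(c)$ if and only if $\pi_\sharp c\notin\cat P_\varphi$. The same holds for~$\psi$. Every closed subset is a filtered intersection of supports, so it meets $\Lambda_\varphi$ if and only if it meets~$\Lambda_\psi$.

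By quasi-compactness and Zorn's Lemma, there is a minimal closed subset $Z'\subset Z$ which meets them. Every point of $Z'\cap\Lambda_\varphi$ or of $Z'\cap\Lambda_\psi$ has closure~$Z'$. So all these points coincide.
\end{proof}

\begin{Prop}
\label{gerbe-prop}
Let $X$ have the resolution property.
\begin{enumerate}
\item[(a)] Let $i:\calG\to X$ be a residual gerbe. For every $C\in\Perf(\calG)$, there is an $a\in\Perf(X)$ with $\ideal C=\ideal{i^*a}$.
\item[(b)] If $\cat P_\varphi=\cat P_\psi$, then $\varphi$ and $\psi$ lie over the same point of $|X|$ and define the same prime on its residual gerbe.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) Represent $C$ by a bounded complex of vector bundles, with boundaries and cycles $B^n\subset Z^n\subset C^n$. By~(S3), the underived counit $i^*i_*C^n\to C^n$ is an isomorphism. So there are vector bundles $W^n$ on $X$ and surjections $i^*W^n\to C^n$.

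Let $Y_1\to X$ be the product over $n$ of the flag bundles which classify chains of locally free quotients
$$W^n\twoheadrightarrow\mathcal C^n\twoheadrightarrow\mathcal C^n/\mathcal B^n\twoheadrightarrow\mathcal C^n/\mathcal Z^n$$
of the same ranks as $C^n$, $C^n/B^n$ and~$C^n/Z^n$. Let $Y\to Y_1$ be the bundle of lines in $\calO\oplus\bigoplus_n\mathcal Hom(\mathcal C^n/\mathcal Z^n,\mathcal B^{n+1})$, and let $\pi:Y\to X$ be the composite. The tautological line gives maps $\mathcal C^n(n)\to\mathcal C^{n+1}(n+1)$. They form a perfect complex $\mathcal C$ on~$Y$, because $\mathcal B^n\subset\mathcal Z^n$. The flags of $C$ and the line spanned by $(1,d_C)$ define a lift $s:\calG\to Y$ of~$i$, and $s^*\mathcal C\simeq C$.

Let $I\subset\calO_Y$ be the ideal of the schematic image of~$s$. By~(S3) and flat base change, $I$ generates the ideal of the section $s(\calG)$ in the noetherian stack $Y_\calG=Y\times_X\calG$. So there is a vector bundle $W$ on $Y$ with a map $W\to I$ whose image generates that ideal. Let $\kappa$ be the Koszul complex of $W\to\calO_Y$. Put $c=\mathcal C\otimes\kappa$ and $a=\pi_\sharp c$.

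The complex $s^*\kappa$ has zero differential, so $C$ is a summand of~$s^*c$. By Lemma~\ref{push-lem}, $C\in\ideal{i^*a}$. Conversely, $i^*a$ is the direct image from $Y_\calG$ of $\mathcal C\otimes\kappa\otimes c^\vee$. The restriction of $\kappa\otimes c^\vee$ to $Y_\calG$ has bounded coherent cohomology supported on~$s(\calG)$. It is thus a finite extension of shifts of sheaves $s_*V$, for vector bundles $V$ on~$\calG$. The direct image of $\mathcal C\otimes s_*V$ is $C\otimes V$. Hence $i^*a\in\ideal C$.

(b) Given distinct points of $|X|$, one of them, say $x$, lies outside the closure of the other, say~$y$. Choose a map from a vector bundle to the ideal of that closure which is non-zero at~$x$. Its Koszul complex has zero fibre at $x$, and has $\unit$ as a summand on~$\calG_y$. So it distinguishes elementary points over $x$ from those over~$y$. Finally, $BE$ is a reduced stack, so an elementary point factors through its residual gerbe by~(S3). Apply~(a).
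\end{proof}

The third operation needs a numerical invariant. The use of idempotents of symmetric groups, and the partitions below, go back to J.~Smith, see~\cite[App.\,C]{rav}. The comparison with the growth of tensor powers is modelled on Deligne~\cite{del}.

\begin{Def}
Let $\cat P$ be a prime of $\Perf(X)$, for a stack $X$ over~$\Fp$. For a simple $\Fp S_n$-module $D$, let $e_D$ be a primitive idempotent with $e_DD\ne0$. It cuts out a summand $e_Da\potimes n$ of~$a\potimes n$. Put
$$\delta_{\cat P}(a)=\sup\big\{\,(\dim D)^{1/n}\ \big|\ n\ge1,\ e_Da\potimes n\notin\cat P\,\big\},$$
with $\sup\varnothing=0$. If $\cat P$ is the preimage of $\cat Q$ under a pull-back functor~$g^*$, then $\delta_{\cat P}(a)=\delta_{\cat Q}(g^*a)$.
\end{Def}

\begin{Lem}
\label{delta-lem}
Let $\cat P$ be a prime of $\Der(E)$, in characteristic $p>0$, and put $\delta=\delta_{\cat P}$.
\begin{enumerate}
\item[(a)] The number $\delta(a)$ is finite, and it is zero for $a\in\cat P$.
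\item[(b)] For an exact triangle $a\to b\to c\to a[1]$, we have $\delta(b)\le\delta(a)+\delta(c)$.
\item[(c)] If $c_1,c_2,\ldots$ lie outside $\cat P$, then $\delta(c_1\oplus\cdots\oplus c_N)\to\infty$ as $N\to\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
Recall that $\Fp$ is a splitting field for the symmetric groups.

(a) Let $a$ be a complex of total dimension~$d$. If $\dim D>d^n$, then $D$ is not a composition factor of $a\potimes n$, so $e_Da\potimes n=0$. Thus $\delta(a)\le d$. The second assertion is clear.

(b) Represent the triangle by a short exact sequence of complexes. Then $b\potimes n$ has an $S_n$-stable filtration whose quotients are induced from the $S_i\times S_j$-complexes $a\potimes i\otimes c\potimes j$, for $i+j=n$. The right module $e_D\Fp S_n$ is projective over $S_i\times S_j$. Decomposing it, we see that $e_D$ turns such a quotient into a sum of complexes $e_{D'}a\potimes i\otimes e_{D''}c\potimes j$, where $D$ is a composition factor of the module induced from $D'\boxtimes D''$. If $e_Db\potimes n\notin\cat P$, then one of these complexes is outside~$\cat P$. Therefore
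$$\dim D\le\binom ni\dim D'\dim D''\le\binom ni\delta(a)^i\delta(c)^j\le\big(\delta(a)+\delta(c)\big)^n.$$

(c) For $n\le N$, the complex $(c_1\oplus\cdots\oplus c_N)\potimes n$ has the equivariant summand $\Fp S_n\otimes(c_1\otimes\cdots\otimes c_n)$. So every simple $\Fp S_n$-module contributes to~$\delta$. It remains to see that the numbers $(\dim D)^{1/n}$ are unbounded. The partition $\big(s(p-1),\ldots,2(p-1),p-1\big)$ of $n=(p-1)s(s+1)/2$ has all hook lengths prime to $p$ and less than~$ps$. Its Specht module has defect zero, so it stays simple modulo~$p$. By the hook formula, its dimension is at least $n!/(ps)^n\ge(n/3ps)^n$, and $n/3ps\to\infty$ with~$s$.
\end{proof}

Let $V$ be a vector bundle of rank two on $X$ which is trivial on the group $E$ of $\varphi=(K,x,E,\xi)$. Then $\bbP(V)\times_XBE=\bbP^1_K\times BE$. A geometric generic point of $\bbP^1_K$ defines a lift $\tilde\varphi$ to $\bbP(V)$, which we call the \emph{generic lift}.

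\begin{Prop}
\label{generic-prop}
Let $X$ be a stack over $\Fp$, and let $V$ be a bundle of rank two which is trivial on the groups of both $\varphi$ and~$\psi$. If $\cat P_\varphi=\cat P_\psi$, then $\cat P_{\tilde\varphi}=\cat P_{\tilde\psi}$.
\end{Prop}

\begin{proof}
Let $\pi:\bbP(V)\to X$ be the projection. It suffices to show, for $c\in\Perf(\bbP(V))$, that
\begin{equation}
\label{growth-eq}
c\in\cat P_{\tilde\varphi}\quad\Longleftrightarrow\quad\sup_{n\ge0}\ \delta_{\cat P_\varphi}\big(\pi_*(c(n))\big)<\infty,
\end{equation}
since the right-hand side depends only on~$\cat P_\varphi$. By base change we may assume that $X=BE$. Write $\cat P=\cat P(E,\xi)$ and $a_n=\pi_*(c(n))$, and let $c_\tau$ be the fibre of $c$ at $\tau\in\mathbb A^1$.

Beilinson's resolution of the diagonal of $\bbP^1$ expresses $c$ as the cone of a map $(\pi^*a_{-1})(-1)\to\pi^*a_0$. So $c_\tau=\cone(g_0+\tau g_1)$ for two fixed morphisms $g_0,g_1:a_{-1}\to a_0$. This cone is perfect over $K[u]/(u^p)$ if and only if $g_0+\tau g_1$ is invertible on the Tate cohomology $\hat H^0\oplus\hat H^1$ over that algebra. These vector spaces are finite-dimensional and commute with field extension. Hence $c\in\cat P_{\tilde\varphi}$ if and only if $c_\tau\in\cat P$ for some $\tau\in K$.

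If there is such a $\tau$, the triangles $a_n\to a_{n+1}\to c_\tau$ and Lemma~\ref{delta-lem} give $\delta(a_n)\le\delta(a_0)<\infty$. If there is none, choose distinct $\tau_1,\tau_2,\ldots$ in~$K$. The triangles $a_n\to c_{\tau_1}\oplus\cdots\oplus c_{\tau_n}\to a_0[1]$ give
$$\delta(a_n)\ge\delta(c_{\tau_1}\oplus\cdots\oplus c_{\tau_n})-\delta(a_0[1]),$$
which tends to infinity. This proves~\eqref{growth-eq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inj-thm}]
Suppose $\cat P_\varphi=\cat P_\psi$. It suffices to find equivalent lifts along some representable morphism. By Proposition~\ref{gerbe-prop}, we may assume that $X$ is a gerbe over a field~$k$. In characteristic zero the groups of $\varphi$ and $\psi$ are trivial and $|X|$ is a point, so we are done. Let the characteristic be $p>0$. By Proposition~\ref{lift-prop}, we may replace $k$ by a finite extension. So we can arrange that $X=BG$ and that all geometric characters of $G$ are defined over~$k$.

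\medbreak
\noindent\textit{Claim: If the group $E$ of $\varphi$ is a proper subgroup of $G_K$, then $\varphi$ and $\psi$ have lifts with the same prime to a gerbe whose stabilizer is a proper subgroup of~$G$, over an extension field.}
\medbreak

By Proposition~\ref{gerbe-prop}, it is enough to find such lifts at a point with smaller stabilizer, on any stack with the resolution property. There are three cases.

Suppose that $G_K$ is not trigonalizable. Let $Y\to BG$ be the flag bundle of a faithful representation. The unipotent group $E$ fixes a flag, so $\varphi$ lifts. Proposition~\ref{lift-prop} gives lifts with the same prime. All geometric stabilizers of $Y$ are trigonalizable, hence proper subgroups.

Suppose that $G$ has a non-trivial character~$\chi$. The bundle $V=\unit\oplus\chi$ is trivial on every elementary subgroup. By Proposition~\ref{generic-prop}, the generic lifts to $\bbP(V)$ have the same prime. Their stabilizer is $\ker\chi$.

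In the remaining case, $G$ is unipotent. By Lemma~\ref{proper-lem}, there is a finite-dimensional $k$-subspace $M_0\subset\Hom(G,\Ga)$ such that a non-zero element of $M_0\otimes_kK$ vanishes on~$E$. Let $Y=\bbP(M_0)\times BG$. Let $V$ be the bundle on $Y$ whose fibre at the line spanned by $m$ is the subrepresentation of $\calO(G)$ spanned by $1$ and~$m$. There, $\Sym^{p^r-1}V$ has fibre~$m^*A_r$. Put
$$Z=\bigcap_{r\ge1}\supp\big(\Sym^{p^r-1}V\big)\subset\Spc(Y).$$
By~\eqref{A-eq}, Proposition~\ref{elem-prop} and faithfulness, an elementary point over the line spanned by $m$ has its prime in $Z$ if and only if $m$ vanishes on its group. So some lift of $\varphi$ has its prime in~$Z$, and Proposition~\ref{lift-prop} gives lifts of $\varphi$ and $\psi$ with a common prime in~$Z$. Pass to their residual gerbe $BG_{k'}$, by Proposition~\ref{gerbe-prop}. On it, $V$ is spanned by $1$ and a non-zero $m\in\Hom(G_{k'},\Ga)$ which vanishes on the groups of both points. By Proposition~\ref{generic-prop}, the generic lifts to $\bbP(V)$ have the same prime. Their stabilizer is $\ker m$. This proves the Claim.

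\medbreak

Apply the Claim, to $\varphi$ or to $\psi$, as long as possible. The process stops, for otherwise we would get a strictly decreasing sequence of subgroups of $G$ over a union of fields. So we may assume that $X=BG$ and that the groups of both points are all of~$G$. They are then given by $k$-linear maps $\xi$ and $\xi'$ from $\Hom(G,\Ga)$ to fields $K$ and~$K'$.

Choose a $k$-basis $(m_j)$ of $\Hom(G,\Ga)$ and map $k[y_j]\to H^*(G)$ by $y_j\mapsto\beta m_j$. By Proposition~\ref{elem-prop}, a homogeneous polynomial maps into $\rho(\cat P_\varphi)$ if and only if it vanishes at $(\xi(m_j)^p)_j$. The same holds for $\psi$ and~$\xi'$. So the vectors $(\xi(m_j)^p)_j$ and $(\xi'(m_j)^p)_j$ are both zero, or they define the same point of $\Proj k[y_j]$. They thus become proportional over a common extension of $K$ and $K'$ over~$k$, and so do $\xi$ and~$\xi'$. Hence $\varphi$ and $\psi$ are equivalent.

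With Theorem~\ref{surj-thm}, the map $\Pi(X)\to\Spc(X)$ is bijective. It sends $\sigma(a)$ to $\supp(a)$, so it is a homeomorphism.
\end{proof}

\section{Examples}
\label{ex-sect}

\begin{Rem}
For a scheme $X$, we have $\Pi(X)=|X|$ as sets, and $\sigma$ is the homological support. Every closed subset with quasi-compact complement is such a support~\cite[Lem.\,3.4]{thom}, so supports separate points even without the resolution property. Theorem~\ref{surj-thm} therefore recovers $\Spc(X)\simeq|X|$, as in~\cite[Cor.\,5.6]{bal05} and~\cite{bks}.
\end{Rem}

\begin{Cor}
\label{group-cor}
Let $G$ be an affine group scheme of finite type over a field~$k$. The primes of $\Der(G)$ correspond bijectively to the pairs of an elementary subgroup $E\subset G_K$, for $K\supset k$ algebraically closed, and a faithful form on $M(E)$, up to conjugation, rescaling and field extension.
\end{Cor}

\begin{proof}
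Theorem~\ref{inj-thm} for $X=BG$.
\end{proof}

\begin{Rem}
For a finite group, $E$ is an elementary abelian $p$-subgroup and $\xi$ is a vector of $E\otimes K$ which lies in no proper $\Fp$-rational subspace. These are Quillen's strata~\cite{qui}. For an infinitesimal group, one finds the infinitesimal one-parameter subgroups of~\cite{sfb}. For any finite group scheme, deleting the point $E=1$ leaves the spectrum of the stable category, as in~\cite[Cor.\,5.10]{bal05}. The stacks of~\cite{lau26} have the resolution property, so Lau's theorem and ours together describe the homogeneous primes of their cohomology rings by elementary points.

For infinite groups there are further primes. For instance, $E=\Ga$ has faithful forms: take the $\xi(t^{p^i})$ algebraically independent over~$k$. By Corollary~\ref{group-cor}, the resulting prime of a group containing $\Ga$ comes from no finite subgroup, over any field.
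\end{Rem}

The next statement is the counterpart for $\GL_n$ of the description of the cohomological variety of its $r$-th Frobenius kernel by $r$-tuples of matrices~\cite{sfb}.

\begin{Thm}
\label{gl-thm}
Let $k$ have characteristic $p>0$. The primes of $\Der(\GL_{n,k})$ correspond bijectively to the sequences $(B_i)_{i\ge0}$ of commuting $n\times n$ matrices with $B_i^p=0$, over algebraically closed fields $K\supset k$, up to field extension, simultaneous conjugation and the rescalings $B_i\mapsto c^{1/p^i}B_i$ for $c\in K^\times$.
\end{Thm}

\begin{proof}
Equip $N=\prod_{i\ge0}K$ with the operator $F(v_0,v_1,\ldots)=(v_1^p,v_2^p,\ldots)$. Let $\bbE$ be the affine group scheme, not of finite type, with coordinate ring $\Sym(N)/(v^p-Fv)$ and with $N$ primitive. A faithful form $\xi$ on $M(E)$ is the same as an $F$-equivariant embedding $M(E)\to N$, namely $m\mapsto(\xi_i(m))_i$. So the pairs $(E,\xi)$ are the quotients of $\bbE$ of finite type. The pairs with $E\subset\GL_{n,K}$ are therefore the representations of $\bbE$ on~$K^n$.

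Associate to $v\in N$ the formal sum $\sum_jv_jt^{1/p^j}$. Finite products of such sums make sense, because a number is a sum of $d$ powers of $1/p$ in only finitely many ways. The relations $v^p=Fv$ hold modulo terms of exponent at least~$p$. So the coefficient of $t^{1/p^i}$ defines a linear form $u_i$ on~$\calO(\bbE)$. The $u_i$ commute under convolution. They vanish at~$1$, so $u_i^p=0$ by the description of the coalgebra in Section~\ref{elem-sect}. We obtain a map of coalgebras from $\calO(\bbE)$ to the finite dual $A^\circ$ of $A=K[u_0,u_1,\ldots]/(u_i^p)$.

This map is an isomorphism. To see this, let $\gm\subset A$ be the maximal ideal, so that $(\gm/\gm^2)^*=N$. Filter $\calO(\bbE)$ by degree in $N$, and $A^\circ$ by the annihilators of the powers of~$\gm$. Both filtrations are exhaustive. The associated graded of $\calO(\bbE)$ is $S=\Sym(N)/(v^p)$. An element of $A^\circ$ which kills $\gm^{d+1}$ induces a form on $\gm^d/\gm^{d+1}$ which involves only a finite-dimensional quotient of $\gm/\gm^2$. Such forms make up~$S_d$. So the associated graded of $A^\circ$ embeds in~$S$, and our map induces the identity of~$S$.

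Hence the representations of $\bbE$ on $K^n$ are the $A$-module structures on $K^n$, that is, the sequences~$(B_i)$. The construction commutes with conjugation and field extension. Replacing $\xi$ by $c\,\xi$ replaces $t$ by $ct$, and thus multiplies $B_i$ by~$c^{1/p^i}$. We conclude by Corollary~\ref{group-cor}.
\end{proof}

\begin{Rem}
The hypothesis on stabilizers cannot be dropped. For an elliptic curve $A$ over $\mathbb C$, the ring $H^*(BA,\calO)$ is polynomial on a class of degree two. This class is not nilpotent, but it vanishes on the trivial subgroup, so Corollary~\ref{nil-cor} fails for~$BA$.
\end{Rem}

\begin{Rem}
Two questions remain open. We do not know whether Theorem~\ref{inj-thm} holds without the resolution property. Also, as in~\cite{fp}, the topology of $\Pi(X)$ is defined by rank varieties, and we have not described its closed subsets independently of perfect complexes. For $\GL_n$, one may ask whether they are exactly the invariant subsets defined by polynomial equations in the entries of the~$B_i$.
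\end{Rem}

\end{document}
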